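\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\wt}{\widetilde}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
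\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Semigroups of complemented subspaces]{Banach spaces with a prescribed semigroup of complemented subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The isomorphism classes of infinite dimensional complemented subspaces of the finite powers of a Banach space form a commutative semigroup with an order unit. D. Zisimopoulou constructed spaces for which this semigroup is $\{0,1,2,\ldots\}$, with $\ell_p$ as its zero. We prove that every countable commutative semigroup with an order unit is realized by a separable reflexive space, and that it is also realized with $\ell_p$, $1\leq p<\infty$, or $c_0$ adjoined as a zero. In particular, there is an indecomposable space whose square is isomorphic to its cube. The proof also shows that every separable unital $C^*$-algebra is isomorphic to the algebra of operators on a reflexive space modulo the strictly singular ones.
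\end{abstract}
\maketitle

\section{Introduction}

Schauder sums with a conditional external norm (\cite{AF}, \cite{AR}) are a source of Banach spaces with few complemented subspaces. Argyros and Raikoftsalis \cite{AR} studied Gowers--Maurey sums of copies of $\ell_p$ or $c_0$. They found $n+1$ isomorphism types of infinite dimensional complemented subspaces in the $n$-th power of such a sum, and asked whether there are others. Zisimopoulou \cite{Z} replaced the external norm by that of Argyros and Haydon \cite{AH}. Her main theorem states that, for $1\leq p<\infty$, the $n$-th power of the resulting nonreflexive space $\cZ_p$ has exactly $n+1$ types, namely $\ell_p,\cZ_p,\ldots,\cZ_p^n$.

For an infinite dimensional Banach space $X$, let $\Sigma(X)$ be the set of isomorphism classes of infinite dimensional complemented subspaces of the spaces $X^n$, $n\in\N$. It is a commutative semigroup under direct sum. The class $u=[X]$ is an \emph{order unit}: for every element $s$ there are an element $t$ and $n\in\N$ with $s+t=nu$. In this language, the theorem of \cite{Z} says that $\Sigma(\cZ_p)$ is the semigroup $\N=\{1,2,\ldots\}$ with $\ell_p$ adjoined as a zero. We show that $\N$ can be replaced by an arbitrary countable commutative semigroup with an order unit. The scalar field $\K$ is $\mathbb R$ or $\mathbb C$.

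The paper is arranged as follows. In Section 2 we attach a Schauder sum $\cZ$ to a subalgebra of the Calkin algebra of Hilbert space. Section 3 contains the estimates for its block sequences, and in Section 4 we determine its operators.

\begin{theorem}\label{A}
Let $A$ be a separable closed unital subalgebra of the Calkin algebra of $\ell_2$, and let $Y$ be one of $\K$, $c_0$, $\ell_p$ $(1\leq p<\infty)$. There is a space $\cZ=\cZ(A,Y)$ with the following properties.
\begin{enumerate}
\item $\cZ$ has a shrinking Schauder decomposition whose members are isomorphic to finite powers of $Y$. It is reflexive if $Y$ is.
\item Let $\cK$ be the closure in $\cL(\cZ)$ of the operators that factor through finite powers of $Y$. Then $\cL(\cZ)/\cK$ is the direct sum of a closed unital subalgebra isomorphic to $A$ and a closed ideal contained in the Jacobson radical.
\end{enumerate}
\end{theorem}

In Sections 5 and 6 we construct the algebras to which this will be applied. We write $\cV(A)$ for the monoid of idempotent matrices over $A$, where $e$ and $f$ are identified if $e=xy$ and $f=yx$ for some matrices $x,y$ over $A$. For a semigroup $S$ we write $S_0$ for $S$ with a new zero adjoined.

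\begin{theorem}\label{B}
Let $S$ be a countable commutative semigroup with an order unit $u$. There is a separable closed unital algebra $A_S$ of operators on a Hilbert space such that $(\cV(A_S),[1])\cong(S_0,u)$.
\end{theorem}

The two theorems are combined in Section 7 to give the main result.

\begin{theorem}\label{C}
Let $S$ be a countable commutative semigroup with an order unit $u$.
\begin{enumerate}
\item There is a separable reflexive space $\cZ$ with $(\Sigma(\cZ),[\cZ])\cong(S,u)$.
\item Let $Y=c_0$ or $Y=\ell_p$, $1\leq p<\infty$. There is a separable space $\cZ$, reflexive if $Y$ is, with $(\Sigma(\cZ),[\cZ])\cong(S_0,u)$, where $[Y]$ corresponds to $0$.
\end{enumerate}
\end{theorem}

Part (1) is a complete description of the countable semigroups of the form $\Sigma(X)$. Part (2) with $S=\N$ and $u=1$ gives spaces whose $n$-th power has exactly $n+1$ types of complemented subspaces, as in \cite{Z}. They are now reflexive for $1<p<\infty$, and $c_0$ is included. Other consequences are collected at the end of the paper. Countability cannot be relaxed to cardinality at most $\mathfrak c$, because there are only $\mathfrak c$ separable spaces up to isomorphism, and $2^{\mathfrak c}$ abelian groups of cardinality $\mathfrak c$.

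Several earlier results should be compared with these. Edelstein and Wojtaszczyk \cite{EW} classified the complemented subspaces of finite sums of $\ell_p$ spaces. Gowers and Maurey \cite{GM2} constructed a new prime space, spaces with a prescribed finite number of types, and spaces with $X^m\simeq X^n$ exactly when $m\equiv n$ modulo a given integer. Among the algebras known to be Calkin algebras are the separable $C(K)$ algebras (Motakis \cite{M}) and the bounded inverse limits of sequences of finite dimensional algebras (Liu and Shen \cite{LS}). Wang and Zhu \cite{WZ} recently obtained the scalars as the Calkin algebra of a reflexive space. All these algebras have finite dimensional quotients, which excludes a relation such as $2[1]=3[1]$ in $\cV(A)$. For rings without a norm, Theorem \ref{B} is due to Bergman and Dicks (\cite{B}, \cite{BD}), and $A_S$ is a completion of an algebra with generators and relations of their kind. The $C^*$-algebra analogue would follow from a conjecture of Ara and Goodearl \cite{AG}; see \cite{ABC} for recent realization results.

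Our algebras $A_S$ are not selfadjoint, so that conjecture is not settled here. We also do not claim that the radical ideal in Theorem \ref{A} is zero, and we do not decide the question of \cite{AR} for the particular spaces considered there.

\section{The definition of the space $\cZ(A,Y)$}

We fix $A$ and $Y$ as in Theorem \ref{A}. The norm will be of mixed Tsirelson type \cite{AD}, with the coding of \cite{GM1}. As in \cite{GM2}, the norming set is made invariant under a family of operators. Our operators are admitted only gradually along the decomposition, a device similar in purpose to the constraints in \cite{M}.

\subsection{The operators $t_i$}
Let $\mathfrak E$ be the preimage of $A$ in $\cL(H)$, $H=\ell_2$, and let $\|\cdot\|_e$ denote the essential norm. The monoid $\cV(A)$ is countable, since close idempotents are equivalent, and idempotents of the Calkin algebra lift to idempotents. Hence there is a countable dense unital subalgebra $\mathfrak E_0$ of $\mathfrak E$, over the rational scalars ($\mathbb Q$ or $\mathbb Q+i\mathbb Q$), such that
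\begin{equation}\label{lift}
\text{every class in $\cV(A)$ comes from an idempotent matrix over $\mathfrak E_0$.}
\end{equation}

Choose strictly increasing finite dimensional subspaces $0=F_0\subset F_1\subset\cdots$ with dense union in $H$, such that $aF_n+a^*F_n\subset F_{n+1}$ for the first $n$ elements $a$ of $\mathfrak E_0$. Put $H_n=F_n\ominus F_{n-1}$. With respect to $H=\bigoplus H_n$, every $a\in\mathfrak E_0$ has a matrix $(a_{mk})$ that is tridiagonal apart from finitely many entries.

\begin{notation}
Let $Z_n=H_n\otimes Y$ with the injective norm, and let $c_{00}$ be the algebraic direct sum of the $Z_n$. We write $\|x\|_\infty$ and $\|x\|_1$ for the maximum and the sum of the norms of the coordinates $x(n)$. The above matrices act on $c_{00}$ through the operators $a_{mk}\otimes I_Y$. An interval $E\subset\N$, finite or infinite, is identified with the corresponding coordinate projection. We put $P_n=[1,n]$ and $Q_n=(n,\infty)$. For vectors or functionals, $x<y$ means $\max\supp x<\min\supp y$. The range of $x$ is the smallest interval containing its support.
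\end{notation}

Let $(a_i)$ enumerate $\{a\in\mathfrak E_0:\|a\|_e<1\}$. Choose $\nu_i\geq i$ such that $a_iQ_{\nu_i}$ is tridiagonal and is a contraction on $H$, and put
\[t_i=\tfrac1{16}a_iQ_{\nu_i}.\]
A \emph{word} of length $\ell\geq0$ is a product $w=E_0t_{i_1}E_1\cdots t_{i_\ell}E_\ell$, where the $E_k$ are intervals. Its entries satisfy
\begin{equation}\label{entries}
\|w_{mk}\|\leq16^{-\ell},\qquad w_{mk}=0\ \text{ if } |m-k|>\ell.
\end{equation}

\subsection{The norming set}
Set $n_0=1$, $m_1=4$ and
\[n_j=m_j^2(2n_{j-1})^{m_j+1},\qquad m_{j+1}=n_j^2\qquad(j\geq1).\]
Choose a countable $1$-norming subset of the unit ball of each $Z_n^*$. Let $\cW_0$ consist of the functionals $\phi\circ w$, where $\phi$ is in one of these sets and $w$ is a word. The rational span $\mathcal Q$ of $\cW_0$ is countable. We can therefore fix an injection $\sigma$, with even values, on the set of finite sequences
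\[(j,q_1,f_1,q_2,\ldots,f_{l-1},q_l),\qquad j,l,q_k\in\N,\quad f_k\in\mathcal Q,\]
whose value at this sequence exceeds $j+q_l$.

\begin{definition}
Let $\cW_j$, $j\geq1$, be the smallest sets with the following two properties, where $\cW=\bigcup_{j\geq0}\cW_j$, $w$ is any word, $d\leq n_j$, and $f_1<\cdots<f_d$ belong to $\cW$.
\begin{enumerate}
\item If $j$ is even and the $\lambda_l$ are rational scalars with $|\lambda_l|\leq1$, then $m_j^{-1}(\sum_l\lambda_lf_l)\circ w\in\cW_j$.
\item If $j$ is odd and there are $q_1,\ldots,q_d$ such that $f_l\in\cW_{j_l}$ for all $l$, where $j_l=\sigma(j,q_1,f_1,\ldots,f_{l-1},q_l)$, then $m_j^{-1}(\sum_lf_l)\circ w\in\cW_j$.
\end{enumerate}
The space $\cZ=\cZ(A,Y)$ is the completion of $c_{00}$ under $\|x\|=\sup_{f\in\cW}|f(x)|$.
\end{definition}

By \eqref{entries} and induction, all coordinates of members of $\cW$ have norm at most one. Thus $\|x\|_\infty\leq\|x\|\leq\|x\|_1$. Every $\cW_j$ is closed under composition with words. Hence words are contractions on $\cZ$, and $(Z_n)$ is a bimonotone Schauder decomposition. We put
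\[\|x\|_{(n)}=\sup\Big\{\sum_{l=1}^d\|E_lx\|:\ d\leq n,\ E_1,\ldots,E_d\text{ disjoint intervals}\Big\}.\]

\begin{lemma}\label{basic}
Let $x\in c_{00}$.
\begin{enumerate}
\item If $j\geq2$ is even, then $\|x\|_{(n_j)}\leq m_j\|x\|$. Consequently a sum of at most $n_j$ successive functionals of norm at most one has norm at most $m_j$.
\item $\|wx\|_{(n)}\leq2\|x\|_{(n)}$ for every word $w$ and every $n$.
\item $|f(x)|\leq\|x\|_\infty$ for $f\in\cW_0$, and $|f(x)|\leq2m_j^{-1}\|x\|_{(n_j)}$ for $f\in\cW_j$, $j\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the definition of $\cW_j$. For (2), let $w$ have length $\ell$ and let $E_1,\ldots,E_d$, $d\leq n$, be disjoint intervals. The $(m,k)$ entry of $E_lw-wE_l$ is $\pm w_{mk}$ if exactly one of $m,k$ lies in $E_l$, and is zero otherwise. At most $4\ell n$ columns $k$ occur, each with at most $2\ell$ rows $m$, and each pair occurs for at most two values of $l$. Therefore
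\[\sum_l\|E_lwx\|\leq\sum_l\|wE_lx\|+16\ell^2\,16^{-\ell}\|x\|_{(n)}\leq2\|x\|_{(n)}.\]
Part (3) follows from \eqref{entries} and (2).
\end{proof}

\section{Rapidly Increasing Sequences in $\cZ$}

The estimates in this section are versions of standard ones (\cite{GM1}, \cite{AH}).

\begin{definition}
A sequence $x_1<\cdots<x_N$ in $c_{00}$ is a \emph{rapidly increasing sequence} (RIS) if there are positive integers $j_1<\cdots<j_N$ such that
\[\|x_k\|_{(n_{j_k})}\leq1,\qquad\sum_{l<k}\|x_l\|_1\leq m_{j_k}\qquad(k\leq N).\]
We write $x_I=\sum_{k\in I}x_k$. If $N=n_j$, the vector $\frac{m_j}{3n_j}\sum_kx_k$ is called a \emph{$j$-average}.
\end{definition}

\begin{proposition}\label{RIS}
Let $(x_k)_{k=1}^{n_j}$ be a RIS, $j\geq1$, and let $I$ range over the subintervals of $[1,n_j]$.
\begin{enumerate}
\item $|f(x_I)|\leq2+2|I|/m_i$ for all $f\in\cW_i$, $i\geq1$.
\item Suppose that $B\geq2$, $\gamma\geq m_j^{-2}$, and $|f(x_I)|\leq B+\gamma|I|$ for all $I$ and all $f\in\bigcup_{i\geq j}\cW_i$. Then $\|\sum_kx_k\|_{(n_{j-1})}\leq(\gamma+2Bm_j^{-2})n_j$.
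\end{enumerate}
\end{proposition}
\begin{proof}
(1) If $j_k\geq i$, then $|f(x_k)|\leq2/m_i$ by Lemma \ref{basic}(3). The last $k$ with $j_k<i$ contributes at most $1$, and the earlier ones together contribute at most $2m_{j_k}/m_i\leq1$.

(2) Put $n=n_{j-1}$ and $\gamma_d=\max\{\gamma,2^{-d}\}$. We prove by induction on $d$ that $\|x_I\|\leq Bn^d+\gamma_d|I|$ for all $I$. This is clear for $d=0$. If it holds for $d$, then, since an interval cuts at most two of the $x_k$,
\begin{equation}\label{step}
\|x_I\|_{(n)}\leq n(Bn^d+2)+\gamma_d|I|\leq2Bn^{d+1}+\gamma_d|I|.
\end{equation}
For $f\in\cW_i$ with $1\leq i<j$, Lemma \ref{basic}(3) bounds $|f(x_I)|$ by half of this. For $i=0$ we have $|f(x_I)|\leq1$, and for $i\geq j$ the hypothesis applies. This completes the induction. Now take $d=m_j$ in \eqref{step}.
\end{proof}

\begin{corollary}\label{exact}
If $y$ is a $j$-average, then $\|y\|_{(n_{j-1})}\leq1$, and $|f(y)|\leq2/m_{\min\{i,j\}}$ for all $f\in\cW_i$ with $i\geq1$, $i\neq j$.
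\end{corollary}
\begin{proof}
For the first claim take $B=2$ and $\gamma=2/m_j$ above. The second follows from the first and Lemma \ref{basic}(3) if $i<j$, and from Proposition \ref{RIS}(1) if $i>j$.
\end{proof}

We shall test operators on the decreasing sequence of balanced sets
\[L_n=\{x\in c_{00}:\ Q_nx=x,\ \|x\|_{(n)}\leq1\}.\]
Two families of $n$ disjoint intervals have fewer than $2n$ intersecting pairs. Hence
\begin{equation}\label{av}
\frac1{2n}\sum_{l=1}^nz_l\in L_n\quad\text{whenever } z_1<\cdots<z_n,\ \ \|z_l\|\leq1,\ \ Q_nz_l=z_l.
\end{equation}

\begin{corollary}\label{shrinking}
For every $\phi\in\cZ^*$ we have $\sup_{x\in L_n}|\phi(x)|\to0$. The decomposition $(Z_n)$ is shrinking and boundedly complete. In particular, Theorem \ref{A}(1) holds.
\end{corollary}
\begin{proof}
If the suprema stay above some $\e>0$, then for every $j$ we can choose a RIS of length $n_j$ with $\phi(x_k)\geq\e$. Corollary \ref{exact} gives $\|\phi\|\geq\e m_j/3$ for all $j$, which is absurd. By \eqref{av}, every bounded block sequence is therefore weakly null, so the decomposition is shrinking. It is boundedly complete by Lemma \ref{basic}(1), since $n_j/m_j\to\infty$. A space with a shrinking and boundedly complete decomposition into reflexive spaces is reflexive.
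\end{proof}

\begin{lemma}\label{james}
Let $n\in\N$.
\begin{enumerate}
\item The span of any normalized block sequence in $\cZ$ contains unit vectors $z_1<\cdots<z_n$ with $\|\sum z_l\|>n/2$.
\item The span of any normalized block sequence in $\cZ^*$ contains unit vectors $\psi_1<\cdots<\psi_n$ with $\|\sum\psi_l\|<2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take an even $j$ with $n\leq n_{j-1}$ and put $m=m_j$, so that $n^m\leq n_j$. Start with $n^m$ terms of the sequence, add them in consecutive groups of $n$, and normalize the sums. After $m$ such rounds one unit vector remains. If (1) fails, its coefficients are at least $(2/n)^m$, so its norm is at least $2^m/m>1$ by Lemma \ref{basic}(1). If (2) fails, its coefficients are at most $2^{-m}$, so its norm is at most $m2^{-m}<1$.
\end{proof}

\section{Bounded linear operators on $\cZ$}

Following the scheme of \cite{GM2}, we introduce on $\cL(\cZ)$ the seminorm
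\[\tn T=\lim_n\ \sup_{x\in L_n}\|Q_nTx\|\leq\|T\|.\]
Let $\mathfrak B$ be the unital algebra generated by the $t_i$. Our first aim is to show that $\mathfrak B$ is dense for this seminorm.

\begin{lemma}\label{pair}
Suppose that $\tn{T-v}\geq\e>0$ for all $v\in\mathfrak B$. Let $v_1,\ldots,v_s\in\mathfrak B$ and $\delta>0$. For every sufficiently large even $j$, and every $q$, there are a $j$-average $y$ and $f\in\cW_j$, both supported after $q$, such that
\[|f(Ty)-\e/3|<\delta,\qquad|f(v_iy)|<\delta\quad(1\leq i\leq s).\]
\end{lemma}
\begin{proof}
Put $v_0=T$. Let $\Omega\subset\K^{s+1}$ be the set of limits of convergent sequences $(\phi_n(v_ix_n))_{i=0}^s$, where $x_n\in L_n$ and $\phi_n=\phi_n\circ Q_n\in\cW$. For all scalars $\lambda_i$,
\[\sup_{\omega\in\Omega}\operatorname{Re}\sum_i\lambda_i\omega_i=\tn{\textstyle\sum_i\lambda_iv_i}\geq\e|\lambda_0|.\]
By the separation theorem, $(\e,0,\ldots,0)$ lies in the closed convex hull of $\Omega$. So for all large $j$ it is within $\delta$, in each coordinate, of the mean of some $\omega^1,\ldots,\omega^{n_j}\in\Omega$.

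Choose pairs $(x_k,\phi_k)$, $k\leq n_j$, one after the other, taking the $k$-th pair far along a sequence that defines $\omega^k$. We can arrange that $(x_k)$ is a RIS, that the $\phi_k$ are successive, that all supports lie after $q$, and that
\[|\phi_k(v_ix_k)-\omega_i^k|<\delta,\qquad|\phi_l(v_ix_k)|<\delta/n_j\quad(l\neq k).\]
For $l<k$ the last condition uses Corollary \ref{shrinking}, and for $l>k$ it uses $\|Q_nv_ix_k\|\to0$. Then $y=\frac{m_j}{3n_j}\sum x_k$ and $f=m_j^{-1}\sum\phi_k$ are as required.
\end{proof}

\begin{proposition}\label{dense}
For every $T\in\cL(\cZ)$ and $\e>0$ there is $v\in\mathfrak B$ with $\tn{T-v}<\e$.
\end{proposition}
\begin{proof}
Assume the contrary. Fix an odd $j$, and put $m=m_j$, $N=n_j$ and $\delta=\min\{1/m,\e/(12N)\}$. For $k\leq N$ we choose inductively an integer $q_k$, a $j_k$-average $y_k$ and $f_k\in\cW_{j_k}$, where $j_k=\sigma(j,q_1,f_1,\ldots,f_{k-1},q_k)$.

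Let $r_k$ be the largest point in the supports of the $y_l,f_l$ with $l<k$, and let $r_1=0$. Let $\mathfrak F_k$ be the finite set of products of at most $m$ factors $t_i$ with $i\leq r_k+m$, the identity included. We require that $y_k$ and $f_k$ are supported after $r_k+2m$ and that
\begin{enumerate}
\item[(a)] $|f_k(Ty_k)-\e/3|<\delta$, and $|f_k(vy_k)|<\delta$ for $v\in\mathfrak F_k$;
\item[(b)] $\|vy_k\|\leq1/m$ for those $v\in\mathfrak F_k$ that have exactly $m$ factors;
\item[(c)] $|f_l(Ty_k)|<\delta$ and $|f_k(Ty_l)|<\delta$ for $l<k$;
\item[(d)] $j_k>j_l$ for $l<k$, and $m_{j_k-1}\geq\sum_{l<k}\|y_l\|_1$.
\end{enumerate}
To achieve this, first take $q_k$ so large that Lemma \ref{pair} applies to $\mathfrak F_k$, $\delta$ and $j_k$, that (d) holds, and that $|f_l\circ T|<\delta$ on $L_{n_{j_k-1}}$ for $l<k$. Then apply that lemma with a very large $q$. This gives (a), and also (c), because $y_k\in L_{n_{j_k-1}}$. For (b), note that a product of members of $(a_i)$ is again a member of $(a_i)$. Hence, if $v$ has $m$ factors, then $vQ_q=16^{1-m}t_iQ_q$ for some $i$ and all large $q$.

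Since $m^{-1}\sum f_k\in\cW_j$, conditions (a) and (c) give
\begin{equation}\label{lower}
\Big\|T\sum_ky_k\Big\|\geq\frac1m\Big(\frac{\e N}3-N^2\delta\Big)\geq\frac{\e N}{4m}.
\end{equation}
By (d) and Corollary \ref{exact}, $(y_k)$ is a RIS. We claim that
\begin{equation}\label{special}
|h(y_I)|\leq4+|I|/m^2\qquad\text{for all } h\in\cW_j \text{ and all intervals } I.
\end{equation}
Write $h=m^{-1}(\sum_lf_l')\circ w$, where $f'_l\in\cW_{j_l'}$ and the $j'_l$ are given by $\sigma$. We estimate the terms $f'_l(wy_k)$. If $j_l'\neq j_k$, Corollary \ref{exact} bounds the term by $2/m_{j+1}=2/N^2$, so these terms total at most $2$. Since $\sigma$ is injective, the remaining pairs are $(l,k)=(1,1),\ldots,(b,b)$ for some $b\geq0$, and $f_k'=f_k$ for $k<b$. The pair $(b,b)$ contributes at most $1$. It remains to consider the numbers $f_k(wy_k)$, each of modulus at most $1$.

Let $w$ have length $\ell$. Write $w=w'w''$, where $w''$ has length $\min\{\ell,m\}$ and $w'$ is the identity if $\ell\leq m$. Let $v$ be obtained from $w''$ by deleting its intervals, of which there are at most $m+1$. The $m$-neighbourhoods of the ranges of the $y_k$ are disjoint. Hence, for all but $2m+2$ values of $k$, each deleted interval either contains or misses the $k$-th neighbourhood, and then $w''y_k\in\{0,vy_k\}$. Let $i$ be the largest index of a factor of $v$, with $i=0$ if there is none. If $\max\supp y_k+m<i$, then $vy_k=0$, because $t_i=t_iQ_i$. After the first $k$ for which this inequality fails, we have $v\in\mathfrak F_k$. So, with at most $2m+3$ exceptions, $|f_k(wy_k)|\leq1/m$: this follows from (a) if $\ell\leq m$, and from (b) if $\ell>m$. Altogether $m|h(y_I)|\leq2m+6+|I|/m$, which proves \eqref{special}.

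By Proposition \ref{RIS}(1), the bound \eqref{special} also holds for $h\in\cW_i$, $i>j$. Proposition \ref{RIS}(2) now gives $\|\sum y_k\|\leq9N/m^2$. With \eqref{lower} we obtain $\|T\|\geq\e m_j/36$ for every odd $j$, a contradiction.
\end{proof}

\begin{lemma}\label{quot}
For $T\in\cL(\cZ)$, the quotient norm $\|T+\cK\|$ equals $\lim_n\|Q_nT\|$ if $Y\neq\ell_1$, and equals $\lim_n\|TQ_n\|$ if $Y=\ell_1$.
\end{lemma}
\begin{proof}
Since $P_n\in\cK$, it suffices to show that the respective limit vanishes on $\cK$. If $R:\cZ\to\ell_1$, then $\|RQ_n\|\to0$ by Corollary \ref{shrinking} and the Schur property.

Let $Y\neq\ell_1$ and $R:Y\to\cZ$. We must show that $\|Q_nR\|\to0$, and this is clear if $Y=\K$. Otherwise $Y^*=\ell_s$ with $s<\infty$. If the claim fails, there are successive $\phi_k\in\cW$ such that $(R^*\phi_k)$ is seminormalized. This sequence is weak$^*$ null, so we may assume that it is equivalent to the unit vector basis of $\ell_s$. Lemma \ref{basic}(1) then gives $n_j^{1/s}=O(m_j)$ for even $j$, whereas $n_j\geq2^{m_j}$.
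\end{proof}

\begin{proposition}\label{pi}
There are bounded unital homomorphisms $\theta:A\to\cL(\cZ)/\cK$ and $\pi:\cL(\cZ)\to A$ such that $\cN=\ker\pi$ equals $\{T:\tn T=0\}$ and contains $\cK$, and $\pi\theta$ is the identity. If $\pi(T)\neq0$, then the identity of $Y$ factors through $T$.
\end{proposition}
\begin{proof}
The matrix $a_i-16t_i$ has finitely many nonzero entries. Hence every $a\in\mathfrak E_0$ acts boundedly on $\cZ$, and $\|a+\cK\|\leq16\|a\|_e$. This action extends by continuity to $\theta$. By Lemma \ref{quot}, $\tn\cdot$ vanishes on $\cK$, so it is also a seminorm on the quotient.

For unit vectors $\xi\in H_k$, $\eta\in H_m$ and $T\in\cL(\cZ)$, define $T_{\eta\xi}\in\cL(Y)$ by $T_{\eta\xi}y=(\eta^*\otimes I_Y)\big((T(\xi\otimes y))(m)\big)$. If $\|y\|\leq1$, then $\xi\otimes y\in L_{k-1}$. Consequently
\begin{equation}\label{slice}
\limsup_{m,k\to\infty}\ \sup_{\xi,\eta}\|T_{\eta\xi}\|\leq\tn T.
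\end{equation}
For $a\in\mathfrak E_0$ we have $a_{\eta\xi}=\langle a\xi,\eta\rangle I_Y$. Since $a$ is eventually tridiagonal, the left side of \eqref{slice} is then at least $\|a\|_e/3$. It follows that $\tn{\theta(a)}\geq\|a\|/3$ for all $a\in A$. So $\theta(A)$ is complete for $\tn\cdot$, and by Proposition \ref{dense} there is for every $T$ a unique $\pi(T)\in A$ with $\tn{T-\theta\pi(T)}=0$. The map $\pi$ is linear and bounded, it has the stated kernel, and $\pi\theta$ is the identity.

To see that $\pi$ is multiplicative, it is enough to show that $\cN$ is an ideal. For $S,T\in\cL(\cZ)$ and fixed $q$, Lemma \ref{quot} gives $\|Q_nSP_qTQ_n\|\to0$. Hence $\tn{ST}\leq\|S\|\sup_{x\in L_q}\|Q_qTx\|$ for all $q$, and $\cN$ is a closed left ideal. By Lemma \ref{basic}(2), $t_iL_{n+1}\subset2L_n$, so $\cN t_i\subset\cN$. Thus $\cN/\cK$ is invariant under right multiplication by $\theta(A)$, as well as by $\cN/\cK$ itself. These two span $\cL(\cZ)/\cK$.

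Finally, if $\pi(T)\neq0$, choose $a\in\mathfrak E_0$ with $\tn{T-a}<\|a\|_e/3$. By \eqref{slice} there are $\xi,\eta$ with $\|(T-a)_{\eta\xi}\|<|\langle a\xi,\eta\rangle|$. Then $T_{\eta\xi}$ is invertible.
\end{proof}

The next proposition completes the proof of Theorem \ref{A}. The use of averages in the dual space is borrowed from \cite{F}.

\begin{proposition}\label{radical}
If $S\in\cN$, then $I-S$ is invertible modulo $\cK$. Hence $\cN/\cK$ is contained in the Jacobson radical of $\cL(\cZ)/\cK$.
\end{proposition}
\begin{proof}
Put $U=I-S$ and suppose first that $Y\neq\ell_1$. We claim that $U^*$ is bounded below on $Q_q^*\cZ^*$ for some $q$. If not, then since the decomposition is shrinking there is a normalized block sequence $(\phi_k)$ in $\cZ^*$ with $\|U^*\phi_k\|\leq2^{-k}$. Given $n$, apply Lemma \ref{james}(2) to $(\phi_k)_{k>n}$ and put $\psi=\frac12\sum\psi_l$. Then $\|\psi\|\leq1$, so its coefficients with respect to $(\phi_k)$ have modulus at most one, and $\|U^*\psi\|\leq2^{-n}$. Choose unit vectors $z_l$ supported in the range of $\psi_l$ with $\psi_l(z_l)>1/2$. By \eqref{av}, $x=\frac1{2n}\sum z_l\in L_n$, and
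\[\|Q_nSx\|\geq|\psi(Sx)|\geq\psi(x)-2^{-n}\geq\tfrac18-2^{-n}.\]
This contradicts $\tn S=0$ and proves the claim. For every $T$ we have $\|P_q^*T^*Q_n^*\|=\|Q_nTP_q\|\to0$. So Lemma \ref{quot} and the claim give $c>0$ with $\|TU+\cK\|\geq c\|T+\cK\|$ for all $T$.

If $Y=\ell_1$, then $U$ is bounded below on some $Q_q\cZ$. Otherwise the same argument, with Lemma \ref{james}(1), produces $x\in L_n$ with $\|x\|>1/4$ and $\|Ux\|\leq2^{-n}$, again contradicting $\tn S=0$. Since now $\|P_qTQ_n\|\to0$, we get $\|UT+\cK\|\geq c\|T+\cK\|$ for all $T$.

In both cases $U+\cK$ is not a two-sided topological divisor of zero, so it is not on the boundary of the group of invertible elements. The same holds for $I-tS$, $0\leq t\leq1$, and the result follows by connectedness.
\end{proof}

\section{The description of the algebra $A_S$}

Sections 5 and 6 are independent of the preceding ones. We fix a countable commutative semigroup $S$ with an order unit $u$. As in \cite{B}, we introduce an invertible matrix for each defining relation of $S$. These matrices act on a Fock space of free product type, as shifts with large weights.

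\subsection{Relations and the Fock space}
Let $R$ be a countable set with a fixed point free involution $r\mapsto\bar r$. Each $r\in R$ has a set $J_r$ of $d_r\in\{1,2\}$ \emph{slots}, and each slot $j$ has a type $\tau(j)\in S$. The pairs $\{r,\bar r\}$ are the following.
\begin{itemize}
\item For each $(a,b)\in S^2$ there is a pair in which $r$ has two slots, of types $a$ and $b$, and $\bar r$ has one slot, of type $a+b$.
\item For each $a\in S$ there is a pair $r_a,\bar r_a$, each with one slot of type $a$.
\end{itemize}
Let $J$ be the disjoint union of the $J_r$, and write $r(j)=r$ for $j\in J_r$. Let $\tau_r$ be the formal sum of the types of the slots of $r$, in the free commutative monoid on the set $S$. The quotient of this free monoid by the relations $\tau_r=\tau_{\bar r}$ is $S_0$. We denote the quotient map by $[\,\cdot\,]$. Fix positive weights $\mu_r=\mu_{\bar r}$ such that
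\begin{equation}\label{weights}
\sum_{r\in R}d_r^2\mu_r^{-2}\leq\frac1{100},
\end{equation}
and put $\mu_j=\mu_{r(j)}$. For a graded Hilbert space $V=\bigoplus_{a\in S}V_a$ we write $V(r)=\bigoplus_{j\in J_r}V_{\tau(j)}$.

We define Hilbert spaces $K_r^n$ and graded Hilbert spaces $\cF^n$ by induction on $n\geq1$. Let $K_r^1$ be spanned by a unit vector $o_r$. Given the spaces $K_r^n$, put
\[\cF_a^n=\bigoplus_{\tau(j)=a}K^n_{r(j)}\otimes e_j,\]
where the symbols $e_j$ label the summands. Define an isometry $\iota_r:K_r^n\to\cF^n(r)$, and the next spaces, by
\[\iota_rk=d_r^{-1/2}(k\otimes e_j)_{j\in J_r},\qquad K_{\bar r}^{n+1}=\cF^n(r)\ominus\iota_rK_r^n.\]
Let $\cF=\bigoplus_n\cF^n$, $K_r=\bigoplus_nK_r^n$ and $K_r^+=K_r\ominus K_r^1$. Every $\cF_a$ is nonzero and separable, and $\cF(r)=\iota_rK_r\oplus K_{\bar r}^+$. Define $g_r:\cF(r)\to\cF(\bar r)$ by
\begin{equation}\label{g}
g_r\iota_ro_r=\iota_{\bar r}o_{\bar r},\qquad g_r\iota_rk=\mu_r^{-1}k\ \ (k\in K_r^+),\qquad g_rk=\mu_r\iota_{\bar r}k\ \ (k\in K_{\bar r}^+).
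\end{equation}
Then $g_{\bar r}=g_r^{-1}$.

\begin{definition}
Let $\mathcal A\subset\cL(\cF)$ be the algebra generated by the projections $p_a$ onto the spaces $\cF_a$ and by the matrix entries of the $g_r$. We let $A_S$ be the norm closure of $p_u\mathcal Ap_u$ in $\cL(\cF_u)$.
\end{definition}

\begin{remark}\label{trees}
For $q,r\in R$, let $C_{qr}$ be the space of scalar matrices $c=(c_{ij})_{i\in J_q,j\in J_r}$ such that $c_{ij}=0$ when $\tau(i)\neq\tau(j)$, and such that $c$ has trace zero if $q=r$. Give it the Hilbert--Schmidt norm and fix a real orthonormal basis. For $k\in K_r^n$ put $kc=(\sum_jc_{ij}\,k\otimes e_j)_{i\in J_q}$. The map $k\otimes c\mapsto kc$ identifies $\bigoplus_rK_r^n\otimes C_{qr}$ with $K_{\bar q}^{n+1}$.

Call the vectors $kc$, where $c$ runs through the chosen bases, the \emph{children} of $k$. Then $o_r$ and its descendants form a tree $T_r$, and the vertices of all these trees provide orthonormal bases of the spaces $K_q$. The subtree starting at any vertex in $K_q$ is canonically a copy of $T_q$.
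\end{remark}

\subsection{Systems and feedbacks}
From now on $V,F,F'$ denote graded Hilbert spaces with finitely many nonzero homogeneous parts. These parts may be infinite dimensional. If they are all finite dimensional, $\dim V$ is the formal sum $\sum_a(\dim V_a)a$. We put $\wt V=\bigoplus_a\cF_a\otimes V_a$.

A map $\wt V\to\wt F$ is \emph{polynomial} if it is a finite sum of maps $x\otimes t$, with $x\in p_b\mathcal Ap_a$ and $t\in\cL(V_a,F_b)$. It is \emph{admissible} if it is a norm limit of polynomial maps. A grading preserving operator $t:V\to F$ induces the \emph{constant} map $1\otimes t$, which we also denote by $t$. Two subspaces of such spaces are \emph{equivalent} if there are admissible maps that restrict to mutually inverse bijections between them.

\begin{remark}\label{perturb}
If an admissible map $\alpha$ has an admissible right inverse $\beta$, then every admissible $\alpha'$ close to $\alpha$ has the right inverse $\beta'=\beta(\alpha'\beta)^{-1}$. The idempotents $1-\beta\alpha$ and $1-\beta'\alpha'$ are close, so $\ker\alpha$ and $\ker\alpha'$ are equivalent. Hence the kernels are all equivalent along a continuous path of admissible maps that have admissible right inverses.
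\end{remark}

\begin{notation}
Let $(D_r)_{r\in R}$ be a family of Hilbert spaces, all but finitely many of them zero. We put
\[\bD=\bigoplus_{j\in J}D_{r(j)},\qquad\bD^\flat=\bigoplus_{j\in J}D_{\overline{r(j)}},\]
where the $j$-th summand has degree $\tau(j)$. Thus $\wt\bD=\bigoplus_r\cF(r)\otimes D_r$, and the operators $g_r\otimes1$ form a polynomial isomorphism $g:\wt{\bD^\flat}\to\wt\bD$. A family of operators $(z_r)$ gives diagonal operators $z=\bigoplus_jz_{r(j)}$ and $z^\flat=\bigoplus_jz_{\overline{r(j)}}$.

Let $h=(h_{ij})_{i,j\in J}$ be an operator between two spaces of this kind. We denote by $\tr h$ the diagonal operator given by the family $d_r^{-1}\sum_{j\in J_r}h_{jj}$. We denote by $\|h\|_\mu$ the operator norm of $(\mu_ih_{ij}\mu_j^{-1})$, and we define a column norm by
\[\|h\|_c^2=\max_r\ \sup_{\|x\|\leq1}\ \frac1{d_r}\sum_{j\in J_r}\sum_{i\in J}\mu_i^2\|h_{ij}x\|^2.\]
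\end{notation}

The norm $\|\cdot\|_\mu$ is submultiplicative and agrees with the usual norm on diagonal operators. Moreover,
\begin{equation}\label{norms}
\|\tr h\|\leq\|h\|_\mu\leq\tfrac1{10}\|h\|_c,\qquad\|h'h\|_c\leq\|h'\|_\mu\|h\|_c,\qquad\|h-\tr h\|_c\leq\|h\|_c.
\end{equation}
Indeed, the $j$-th column of $(\mu_ih_{ij}\mu_j^{-1})$ has norm at most $d_{r(j)}^{1/2}\mu_j^{-1}\|h\|_c$, so \eqref{weights} gives the factor $1/10$. The last inequality holds because subtracting their mean from the vectors $h_{jj}x$, $j\in J_r$, does not increase the sum of the squares of their norms.

\begin{definition}
A \emph{system} consists of a space $V$, a family $(W_r)$ as above with $W_r=W_{\bar r}$, and a grading preserving operator $\rho:V\to\bW$. In this case $g$ is an involution of $\wt\bW$, and we put
\[N=(1-g)\wt\bW,\qquad\partial=(1-g)\rho:\wt V\to N.\]
A \emph{feedback} for the system consists of a family $(D_r)$, operators $\kappa_r:D_r\to W_r$ for which every $\Delta_r=\kappa_r\kappa_r^*+\kappa_{\bar r}\kappa_{\bar r}^*$ is invertible, and grading preserving operators $s:\bD\to V$ and $h:\bD\to\bD^\flat$ such that
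\begin{equation}\label{feedback}
\rho s=\kappa+\kappa^\flat h,\qquad\|h\|_\mu\leq1/10.
\end{equation}
The feedback is \emph{stable} if $\tr h=0$ and $\|h\|_c<1$.
\end{definition}

Keeping one coordinate from each pair $\{r,\bar r\}$ identifies $N$, by polynomial maps, with a space of the form $\wt F$. So Remark \ref{perturb} applies to the maps $\partial$. If $z$ is an invertible diagonal operator on $\bW$ with $z=z^\flat$, then $z$ commutes with $g$. Replacing $\rho,\kappa$ by $z\rho,z\kappa$ therefore preserves $\ker\partial$ and \eqref{feedback}. Taking $z=\Delta^{-1/2}$, we can \emph{normalize} a feedback, so that the positive operators $X_r=\kappa_r\kappa_r^*$ satisfy $X_r+X_{\bar r}=1$.

Polynomial maps are reduced to systems by a form of Higman's linearization trick \cite{H}.

\begin{lemma}\label{linear}
Let $\alpha:\wt F\to\wt{F'}$ be a surjective polynomial map. There are a family $(U_r)$ and a system with $W_r=U_r\oplus U_{\bar r}$ and $V=F\oplus\bU$ such that the following hold.
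\begin{enumerate}
\item The system has a feedback in which $\kappa_r$ is the inclusion of $U_r$ in $W_r$.
\item There is a closed graded subspace $V^0\subset V$ with $V/V^0\simeq F'$ as graded spaces, such that $\partial\wt{V^0}=N$ and $\ker\partial\cap\wt{V^0}$ is equivalent to $\ker\alpha$.
\end{enumerate}
If $F$ is finite dimensional, then so are $V$ and the $W_r$.
\end{lemma}
\begin{proof}
To apply the $(i,j)$ entry of $g_{\bar r}$ to a vector, we can put the vector in slot $j$, put zero in any other slot, apply $g_{\bar r}$, and read slot $i$. Hence $\alpha f$ can be computed from $f$ in finitely many steps of the following kind. Each step produces a vector $g_{\bar r}z\in\cF(r)\otimes U$, where $U$ is a copy of some $F_a$ and $z$ is obtained by a constant map from $f$ and the vectors produced earlier. At the end, $\alpha f$ is obtained by a constant map $\gamma$ from $f$ and all these vectors.

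Let $U_r$ be the sum of the spaces $U$ used with $g_{\bar r}$. The steps together form one equation $x=g(B_0f+Bx)$ for $x\in\wt\bU$, with constant maps $B_0:F\to\bU^\flat$ and $B:\bU\to\bU^\flat$. Since $B$ leads from each step to later steps only, $gB$ is nilpotent. For the same reason we obtain $\|B\|_\mu\leq1/10$ on multiplying the norm of the space of the $l$-th step by $\e^l$, with $\e$ small.

Define $\rho(f,x)=(x,B_0f+Bx)\in\bU\oplus\bU^\flat=\bW$. Then (1) holds with $D_r=U_r$, $sx=(0,x)$ and $h=B$. The projection onto $\wt\bU$ identifies $N$ with $\wt\bU$, and turns $\partial(f,x)$ into $(1-gB)x-gB_0f$. So $\partial$ is onto, and its kernel is the graph of a polynomial map on $\wt F$. On this graph $\gamma(f,x)=\alpha f$. Thus $(\partial,\gamma):\wt V\to N\oplus\wt{F'}$ is onto, with kernel equivalent to $\ker\alpha$. In particular $\gamma:V\to F'$ is onto, and $V^0=\ker\gamma$ satisfies (2).
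\end{proof}

\section{Idempotents over $A_S$}

We first show that surjectivity of $\partial$ can be expressed by the identity \eqref{feedback}, which involves only constant maps. We then deform this identity to a trivial one.

\begin{lemma}\label{exists}
If $\partial$ is onto, then the system has a stable feedback.
\end{lemma}
\begin{proof}
We use the bases of Remark \ref{trees}. An element $v\in\wt V$ is a square summable family that assigns to each vertex $k\in K_r$ a vector $v(k)=(v_j(k))_{j\in J_r}\in V(r)$, where $v_j(k)$ is the coefficient of $k\otimes e_j$. Let $\rho_i:V\to W_{r(i)}$ be the components of $\rho$, and put
\[\bar v(k)=d_r^{-1/2}\sum_{j\in J_r}\rho_jv_j(k).\]
By \eqref{g}, the coefficient of $\partial v$ at $\iota_ro_r$ is $\bar v(o_r)-\bar v(o_{\bar r})$. For a child $kc$ of $k$, where $c\in C_{qr}$, its coefficient at $\iota_{\bar q}(kc)$ is
\begin{equation}\label{vertex}
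\bar v(kc)-\mu_q\sum_{i\in J_q,\,j\in J_r}c_{ij}\,\rho_iv_j(k).
\end{equation}
Let $D_r$ be the Hilbert space of square summable families $v$ on $T_r$ for which all the expressions \eqref{vertex} vanish, and let $\kappa_rv=\bar v(o_r)$. Given $w\in W_r$, solve $\partial v=(1-g)(\iota_ro_r\otimes w)$ and restrict $v$ to $T_r$ and to $T_{\bar r}$. This shows that $W_r=\kappa_rD_r+\kappa_{\bar r}D_{\bar r}$, so $\Delta_r$ is invertible.

For $v\in D_r$ and a basis element $c\in C_{qr}$, let $v^c\in D_{\bar q}$ be the restriction of $v$ to the subtree starting at $o_rc$. For $j\in J_r$ and $i\in J_q$ put
\[s_jv=d_r^{1/2}v_j(o_r),\qquad h_{ij}v=d_r^{1/2}\mu_q^{-1}\sum_cc_{ij}v^c,\]
the sum being over the basis of $C_{qr}$. These maps preserve the grading, and $\tr h=0$. By \eqref{vertex}, the matrix $(\kappa_{\bar q}h_{ij}v)_{i,j}$ is the orthogonal projection of $(\rho_is_jv)_{i,j}$ onto $C_{qr}\otimes W_q$. That is,
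\[\kappa_{\bar q}h_{ij}v=\rho_is_jv-\delta_{ij}\kappa_rv,\]
which is the identity in \eqref{feedback}. Also
\[\frac1{d_r}\sum_{j\in J_r}\sum_i\mu_i^2\|h_{ij}v\|^2=\sum_{q}\sum_c\|v^c\|^2\leq\|v\|^2.\]
We discard the spaces $D_r$ with $W_r=0$, which affects neither the identity nor this bound. So $\|h\|_c\leq1$.

To obtain strict inequality, replace each $\mu_r$ in \eqref{g} by $\lambda\mu_r$. Only finitely many $g_r$ occur in $\partial$, they depend continuously on $\lambda$, and surjectivity is an open condition. We may therefore carry out the construction with some $\lambda>1$. The identity in \eqref{feedback} does not involve the weights, and with the original weights we now have $\|h\|_c\leq1/\lambda$.
\end{proof}

\begin{lemma}\label{split}
If the system has a stable feedback, then $\partial$ has an admissible right inverse.
\end{lemma}
\begin{proof}
We first show that the operator $gh$ on $\wt\bD$ has spectral radius less than one. Let $M=\bigoplus_r\iota_rK_r\otimes D_r$, and let $x=(\iota_rx_r)_r\in M$, with $x_r\in K_r\otimes D_r$. The $i$-th component of $hx$ is the orthogonal sum
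\[\sum_jd_{r(j)}^{-1/2}\,(h_{ij}x_{r(j)})\otimes e_j.\]
Since $\tr h=0$, the component of $hx$ in $\cF(q)\otimes D_{\bar q}$ is annihilated by $\iota_q^*$, so it lies in $K_{\bar q}^+\otimes D_{\bar q}$. By \eqref{g}, $ghx\in M$ and
\[\|ghx\|^2=\sum_{i,j}\mu_i^2d_{r(j)}^{-1}\|h_{ij}x_{r(j)}\|^2\leq\|h\|_c^2\|x\|^2.\]
Next, by \eqref{g}, $g$ followed by the projection onto $M^\perp$ is a contraction. It commutes with multiplication by the weights, because $\mu_r=\mu_{\bar r}$. So the compression of $gh$ to $M^\perp$ is similar to an operator of norm at most $\|h\|_\mu<1$. Thus $gh$ is triangular with both diagonal blocks of spectral radius less than one. The Neumann series shows that $(1-gh)^{-1}$ is admissible.

We have $\kappa g=g\kappa^\flat$, and hence $(1-g)\kappa g=-(1-g)\kappa^\flat$. Therefore
\[\partial s=(1-g)\kappa(1-gh),\qquad(1-g)\kappa(\kappa^*-g\kappa^{\flat*})=(1-g)\Delta.\]
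So $\beta=s(1-gh)^{-1}(\kappa^*-g\kappa^{\flat*})\Delta^{-1}$ satisfies $\partial\beta=1-g$, and $\beta/2$ is a right inverse on $N$.
\end{proof}

The next lemma provides the invariant that separates the elements of $S_0$.

\begin{lemma}\label{chi}
Suppose that $V$ and the $W_r$ are finite dimensional and that the system has a feedback. Normalize it, and let $l_r^*$ be the number of eigenvalues of $X_r$ greater than $1/3$, counted with multiplicity. Choose integers $0\leq l_r\leq l_r^*$ with $l_r+l_{\bar r}=\dim W_r$. Then $\dim V-\sum_rl_r\tau_r$ has nonnegative coefficients, and its class
\[\chi=\Big[\dim V-\sum_rl_r\tau_r\Big]\in S_0\]
depends neither on the $l_r$ nor on the feedback.
\end{lemma}
\begin{proof}
Such integers exist because $X_r+X_{\bar r}=1$. Let $P$ be the spectral projection of the diagonal operator $X$ for $(1/3,1]$. Then
\[P\rho s\kappa^*P=PXP+P\kappa^\flat h\kappa^*P.\]
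On $P\bW$ the first summand has a diagonal inverse of norm at most $3$, and the second has $\mu$-norm at most $1/10$. So the sum is invertible on $P\bW$. It factors through $V$ and preserves the grading. Hence
\begin{equation}\label{room}
\dim V\geq\sum_rl_r^*\tau_r\quad\text{coefficientwise.}
\end{equation}

Any two choices of $(l_r)$ are connected, through allowed choices, by moves that replace one pair $(l_r,l_{\bar r})$ by $(l_r+1,l_{\bar r}-1)$. For such a move, $x=\dim V-\sum_ql_q\tau_q-\tau_r$ is nonnegative by \eqref{room}. The classes before and after the move are $[x+\tau_r]$ and $[x+\tau_{\bar r}]$, which are equal.

Two feedbacks, taken before normalization and indexed by $0$ and $1$, are joined by the path of feedbacks
\[D_r=D_r^0\oplus D_r^1,\quad\kappa=(\sqrt{1-t}\,\kappa^0,\sqrt t\,\kappa^1),\quad s=(\sqrt{1-t}\,s^0,\sqrt t\,s^1),\quad h=h^0\oplus h^1.\]
The normalized operators $X_r$ depend continuously on $t\in[0,1]$. A choice of $(l_r)$ that is allowed at $t$ is therefore allowed near $t$. So $\chi$ is locally constant, and hence constant.
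\end{proof}

\begin{proposition}\label{kernel}
If $\partial$ is onto, then $\ker\partial$ is equivalent to a space $\wt F$. If $V$ and the $W_r$ are finite dimensional, we can take $F$ finite dimensional with $[\dim F]=\chi$.
\end{proposition}
\begin{proof}
\emph{Step 1: a normal form.} Take a normalized stable feedback, by Lemma \ref{exists}. Write $\kappa_r=X_r^{1/2}\omega_r$ in polar form, and replace $\kappa,s,h$ by $X^{1/2},s\omega^*,\omega^\flat h\omega^*$. This is again a stable feedback, now with $D_r=W_r$. Split $W_r=U_r\oplus U_{\bar r}$ into spectral subspaces of $X_r$, in such a way that $X_r\geq1/2$ on $U_r$ for every $r$. Multiply $\rho$ and $\kappa$ by the diagonal operator $\max\{X_r,X_{\bar r}\}^{-1/2}$. After this, $\kappa_r=1\oplus y_{\bar r}$ on $U_r\oplus U_{\bar r}$, where each $y_r$ is a contraction on $U_r$.

Write $h$ in blocks $h^{11},h^{12},h^{21},h^{22}$ with respect to $\bW=\bU\oplus\bU^\flat$. Then \eqref{feedback} reads
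\[\rho s=G(y,h):=\begin{pmatrix}1+yh^{11}&yh^{12}\\ h^{21}&y^\flat+h^{22}\end{pmatrix}.\]
For a family $z$ of operators $z_r\in\cL(U_r)$ with $\|z\|\leq2$, the operator $1+zh^{11}$ is invertible by \eqref{norms}. Put
\[\Phi(z)=h^{21}(1+zh^{11})^{-1}zh^{12}.\]
The Schur complement $G^{22}-G^{21}(G^{11})^{-1}G^{12}$ of $G=G(y,h)$ is $\Gamma=y^\flat+h^{22}-\Phi(y)$. From
\[\Phi(z)-\Phi(z')=h^{21}(1+zh^{11})^{-1}(z-z')(1+h^{11}z')^{-1}h^{12}\]
and \eqref{norms} we get
\begin{equation}\label{lip}
\|\Phi(z)-\Phi(z')\|_c\leq\tfrac1{10}\big(\tfrac54\big)^2\|z-z'\|\leq\tfrac16\|z-z'\|.
\end{equation}

\emph{Step 2: deformation of $(y,h)$.} For $0\leq t\leq1$ consider the equation
\[y_t^\flat=ty^\flat+\tr\Xi_t,\qquad\text{where}\quad\Xi_t=t\big(\Phi(ty_t)-\Phi(y)\big).\]
By \eqref{norms} and \eqref{lip}, the right side defines a map of the ball $\|y_t\|\leq2$ into itself, with Lipschitz constant at most $1/60$. So there is a unique solution $y_t$ in this ball. It is continuous in $t$, with $y_0=0$ and $y_1=y$. Moreover,
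\[\|ty_t-y\|\leq1-t^2+\tfrac1{60}\|ty_t-y\|.\]
Hence $\|ty_t-y\|\leq3(1-t)$, and so $\|\Xi_t\|_c\leq(1-t)/2$. Put
\[h_t=th+\begin{pmatrix}0&0\\0&\Xi_t-\tr\Xi_t\end{pmatrix},\qquad G_t=G(y_t,h_t).\]
Then $h_0=0$, $h_1=h$, $\tr h_t=0$ and
\[\|h_t\|_c\leq t\|h\|_c+(1-t)/2<1.\]
The block $G_t^{11}=1+ty_th^{11}$ is invertible, and the Schur complement of $G_t$ is
\[y_t^\flat+th^{22}+\Xi_t-\tr\Xi_t-t\Phi(ty_t)=t\Gamma.\]

\emph{Step 3: deformation of $\rho$.} Let $F$ be the kernel of the component $V\to\bU$ of $\rho$. Since $G^{11}$ is invertible, $V=s\bU\oplus F$, and this component identifies $s\bU$ with $\bU$. In these coordinates $\rho$ and $s$ are the values at $t=1$ of
\[\rho_t=\begin{pmatrix}1&0\\ G_t^{21}(G_t^{11})^{-1}&tb\end{pmatrix},\qquad s_t=\begin{pmatrix}G_t^{11}&G_t^{12}\\0&b'\end{pmatrix},\]
for some grading preserving operators $b,b'$ with $bb'=\Gamma$. By Step 2, $\rho_ts_t=G_t$ for every $t$. So $\rho_t$ has the stable feedback formed by $s_t$, $h_t$ and $\kappa_r=1\oplus(y_t)_{\bar r}$, for which $\Delta_r\geq1$. By Lemma \ref{split} and Remark \ref{perturb}, the kernels of the maps $(1-g)\rho_t$ are all equivalent. Now $\rho_0$ is the projection onto $\bU$, and $1-g$ is injective on $\wt\bU$, because $g$ maps $\wt\bU$ into $\wt{\bU^\flat}$. So the kernel at $t=0$ is $\wt F$.

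In the finite dimensional case, $l_r=\dim U_r$ is an allowed choice in Lemma \ref{chi}, and $\dim F=\dim V-\sum_rl_r\tau_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $V$ be $\K^n$, placed in degree $u$. Then $M_n(A_S)$ is the algebra of admissible maps on $\wt V=\cF_u^n$. Two idempotent matrices define the same element of $\cV(A_S)$ exactly when their images are equivalent.

We first show that the image of an idempotent $e\in M_n(A_S)$ is equivalent to some $\wt F$ with $F$ finite dimensional. Let $\mathsf s$ be the unilateral shift on $\ell_2$. The admissible map $(1-e)\otimes1+e\otimes\mathsf s^*$ on $\wt V\otimes\ell_2$ has the right inverse $(1-e)\otimes1+e\otimes\mathsf s$, and its kernel is a copy of $\im e$. By Remark \ref{perturb}, $\im e$ is equivalent to the kernel of a surjective polynomial map. By Lemma \ref{linear}(2), and Proposition \ref{kernel} applied to the system restricted to $V^0$, it is equivalent to some $\wt F$. The identity of $\wt F$ then factors admissibly through $\cF_u^n$. So it is a limit of finite sums of maps $x\otimes t$ with $t$ of finite rank. Compressing to $\xi\otimes F_a$, for a unit vector $\xi\in\cF_a$, we see that the identity of $F_a$ is compact. Thus $F$ is finite dimensional.

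Next, for finite dimensional $F$ and $F'$, we show that $\wt F$ and $\wt{F'}$ are equivalent if and only if $[\dim F]=[\dim F']$. The isomorphisms $g_r$ give the ``if'' part. Conversely, an admissible isomorphism can be approximated by an invertible polynomial map $\alpha:\wt F\to\wt{F'}$. Take the system of Lemma \ref{linear}. The feedback in part (1) of that lemma gives $\chi=[\dim F]$. On the other hand, $\partial$ maps $\wt{V^0}$ bijectively onto $N$. By Proposition \ref{kernel}, the system restricted to $V^0$ has invariant zero. So it has a feedback with allowed integers $l_r$ such that $\dim V^0=\sum_rl_r\tau_r$. This is also a feedback for the whole system, and it gives $\chi=[\dim V-\dim V^0]=[\dim F']$.

Therefore $[e]\mapsto[\dim F]$ is a well defined injective homomorphism $\cV(A_S)\to S_0$, which sends $[1]$ to $u$. It is onto: given $a\in S$, choose $b$ and $n$ with $a+b=nu$, and note that $\cF_a\oplus\cF_b$ is equivalent to $\cF_u^n$.
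\end{proof}

The relations $r_a$ were included for the sake of the next lemma. It will allow complemented subspaces to absorb finite dimensional spaces.

\begin{lemma}\label{embed}
The algebra $A_S$ embeds isometrically and unitally in the Calkin algebra of $\ell_2$ in such a way that the following holds.
\begin{enumerate}
\item[$(*)$] For every nonzero idempotent $e\in M_n(A_S)$ there is $z\in eM_n(A_S)e$ such that $z+1-e$ is invertible in $M_n(A_S)$ and has Fredholm index one.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi$ be the orthogonal projection of $\cF$ onto the closed span of the vectors $k\otimes e_j$ with $k\in\bigcup_aT_{r_a}$. It commutes with every $p_a$. By \eqref{g}, the operators $g_r$ respect the decomposition into trees, except that $\iota_ro_r$ is sent to $\iota_{\bar r}o_{\bar r}$. So $\Pi$ commutes with the closure of $\mathcal A$ modulo compact operators, and the compression of $g_{r_a}$ to $\Pi\cF_a$ is onto with one dimensional kernel. The map
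\[x\mapsto(x\otimes1)\oplus\Pi x\Pi\in\cL\big((\cF_u\otimes\ell_2)\oplus\Pi\cF_u\big)\]
induces an isometric unital homomorphism into the Calkin algebra.

If $e\neq0$, the preceding proof shows that $\im e$ is equivalent to some $\cF_a$. Thus $e=xy$ and $yx=p_a$, with $x,y$ admissible. Put $z=xg_{r_a}y$. Then $z+1-e=1+x(g_{r_a}-1)y$ has the inverse $xg_{\bar r_a}y+1-e$. Since $1+BC$ and $1+CB$ have the same index, its compression has the same index as the compression of $g_{r_a}$, namely one.
\end{proof}

\section{Complemented subspaces of $\cZ^n$}

We return to the space $\cZ=\cZ(A,Y)$. The maps $\theta$ and $\pi$ of Proposition \ref{pi} are applied entrywise to matrices.

\begin{lemma}\label{index}
Let $Y=\K$ and $T\in\cL(\cZ^n)$. If $\pi(T)$ is invertible in $M_n(A)$, then $T$ is Fredholm, and its index is that of $\pi(T)$ in the Calkin algebra of $H^n$.
\end{lemma}
\begin{proof}
Put $z=\pi(T)$. By Proposition \ref{radical}, the segment from $T+\cK$ to $\theta(z)$ consists of invertible elements. It therefore suffices to compare $z$ and $\theta(z)$.

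Let $\Lambda$ be the $\ell_1$-sum of the spaces $H_k$. It embeds continuously and densely in both $H$ and $\cZ$, and each $a\in\mathfrak E_0$ acts on $\Lambda$ with essential norm at most $3\|a\|_e$. Choose $a,a'\in M_n(\mathfrak E_0)$ whose classes are very close to $z$ and $z^{-1}$. Then $a$ has the index of $z$ on $H^n$ and the index of $\theta(z)$ on $\cZ^n$. On each of $\Lambda^n,H^n,\cZ^n$, the products $aa'$ and $a'a$ are close to the identity modulo compact operators. So $a$ and $a'$ are Fredholm there, with $\ind a+\ind a'=0$. On passing from $\Lambda^n$ to either of the larger spaces, the dimension of a kernel cannot decrease and, by density, that of a cokernel cannot increase. Neither index can decrease and their sum remains zero, so both are unchanged.
\end{proof}

\begin{proposition}\label{classify}
Assign to the image of a projection $P\in\cL(\cZ^n)$ the class $[\pi(P)]\in\cV(A)$.
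\begin{enumerate}
\item If $Y\neq\K$, this is an isomorphism of $\Sigma(\cZ)$ onto $\cV(A)$, and it sends $[Y]$ to $0$.
\item If $Y=\K$ and $A$ satisfies $(*)$, it is an isomorphism of $\Sigma(\cZ)$ onto $\cV(A)\setminus\{0\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Projections with isomorphic images are equivalent idempotents, so the assignment is well defined and additive. By \eqref{lift}, every class in $\cV(A)$ comes from a projection.

Call an operator between two Banach spaces \emph{small} if it is a norm limit of operators that factor through finite powers of $Y$. If a projection is small, the identity of its image factors through a finite power of $Y$. By Pe\l czy\'nski's theorem \cite{P}, that image is finite dimensional or isomorphic to $Y$. A radical contains no nonzero idempotent, so by Proposition \ref{radical}, $\pi(P)=0$ if and only if $P$ is small. Since $Y$ is complemented in $\cZ$, this settles the class $0$ in both cases.

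Suppose that $\pi(P)\neq0$. We claim that
\begin{equation}\label{absorb}
\im P\oplus Y\simeq\im P.
\end{equation}
In case (1), Proposition \ref{pi}, applied to an entry of $P$, shows that $\im P$ contains a complemented copy of $Y$, and $Y\oplus Y\simeq Y$. In case (2), take $z$ from $(*)$ for $e=\pi(P)$, and take $T=PTP$ with $\pi(T)=z$. By Lemma \ref{index}, $T+I-P$ has index one. So $T$ is a Fredholm operator of index one on $\im P$, which gives \eqref{absorb}. In both cases it follows that $\im P$ absorbs the image of any small projection.

It remains to prove injectivity on the nonzero classes. Let $[\pi(P)]=[\pi(Q)]\neq0$. Lifting the equivalence, we obtain $U:\im P\to\im Q$ and $U':\im Q\to\im P$ such that $U'UP-P$ and $UU'Q-Q$ have entries in $\cN$. By Proposition \ref{radical}, $U$ is invertible modulo small operators; let $U''$ be such an inverse. Approximate $I-U''U$, within distance less than one, by a product $\beta\alpha$, where $\alpha:\im P\to Y^k$ and $\beta:Y^k\to\im P$. Then $U''U+\beta\alpha$ is invertible, so
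\[C=(U,\alpha):\im P\to\im Q\oplus Y^k\]
has a left inverse $C'$. Since $C$ is invertible modulo small operators, the projection $I-CC'$ is small. Thus $\im P\oplus\im(I-CC')\simeq\im Q\oplus Y^k$, and \eqref{absorb} gives $\im P\simeq\im Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Embed $A_S$ in the Calkin algebra as in Lemma \ref{embed}. Apply Theorem \ref{B} and Proposition \ref{classify} to $\cZ(A_S,\K)$ for part (1), and to $\cZ(A_S,Y)$ for part (2). Reflexivity follows from Corollary \ref{shrinking}.
\end{proof}

We close with some consequences. Isomorphisms between finite sums, as in (2) below, are the subject of Galego's work on the decomposition method (see \cite{G}). The case $k=1$ is due to Gowers and Maurey \cite{GM2}.

\begin{corollary}
Each of the following is realized by a separable reflexive space $X$.
\begin{enumerate}
\item The isomorphism classes of infinite dimensional complemented subspaces of $X$ itself are closed under direct sum, and they form any prescribed nonempty finite commutative semigroup.
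\item Given $k,d\in\N$, we have $X^m\simeq X^n$, for $m<n$, exactly when $m\geq k$ and $d$ divides $n-m$. For $k\geq2$ the space $X$ is indecomposable. In particular, $X^2\simeq X^3$ does not imply $X\simeq X^2$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), let $u$ be an idempotent multiple of the sum of all elements of $S$. Then every $s$ satisfies $s+t=u$ for some $t$, and Theorem \ref{C}(1) applies. For (2), take the semigroup with one generator $u$ and the relation $ku=(k+d)u$. If $k\geq2$, then $u$ is not a sum of two elements.
\end{proof}

The last corollary does not use Sections 5 and 6. Its second part answers \cite[Problem 5]{M} for countable groups. Finitely generated torsion free groups were realized by Laustsen \cite{L}.

\begin{corollary}
Let $\K=\mathbb C$.
\begin{enumerate}
\item Every separable unital $C^*$-algebra is isomorphic, as a Banach algebra, to the quotient of $\cL(X)$ by the strictly singular operators, for some separable reflexive space $X$.
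\item For all countable abelian groups $G_0,G_1$ there is a separable reflexive space $X$ with $K_i(\cL(X))\cong G_i$ for $i=0,1$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Embed the $C^*$-algebra $A$ unitally in the Calkin algebra and put $X=\cZ(A,\K)$. If $T$ is strictly singular, then $I-T'T$ is Fredholm for every $T'$. So $\pi(T)$ lies in the radical of $A$, which is zero. If $T$ is not strictly singular, it is bounded below on the span of a block sequence. Lemma \ref{james}(1) and \eqref{av} give $x_n\in L_n$ with $\|Tx_n\|\geq c>0$. For every $q$ we have $P_qTx_n\to0$ by Corollary \ref{shrinking}, and hence $\tn T\geq c$. So $\ker\pi$ is the ideal of strictly singular operators.

(2) There is a separable unital simple nuclear $C^*$-algebra $A$ in the bootstrap class with $K_0(A)=G_0$ and $K_1(A)=G_1\oplus\mathbb Z$ (see \cite[Section 4.3]{R}). By the universal coefficient theorem \cite[Section 23]{Bl}, the projection $K_1(A)\to\mathbb Z$ is the index map of an embedding of $A$ in the Calkin algebra. We make the embedding unital by passing to a corner, and put $X=\cZ(A,\K)$. Dividing a Banach algebra by a closed ideal contained in its radical does not change its $K$-groups, so $K_i(\cL(X)/\cK)=K_i(A)$. The ideal $\cK$ is the closure of the union of the matrix algebras $P_n\cL(X)P_n$, so $K_0(\cK)=\mathbb Z$ and $K_1(\cK)=0$. By Lemma \ref{index}, the index map $K_1(A)\to K_0(\cK)$ is the above projection. The six term exact sequence now gives the result.
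\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} P. Ara, J. Bosa, L. Cantier, E. Pardo and E. Vilalta, \emph{Super adaptable graphs and the realization problem}, arXiv:2609.21420.

\bibitem{AG} P. Ara and K. R. Goodearl, \emph{$C^*$-algebras of separated graphs}, J. Funct. Anal. 261 (2011).

\bibitem{AD} S. A. Argyros and I. Deliyanni, \emph{Examples of asymptotic $\ell_1$ Banach spaces}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem{AF} S. A. Argyros and V. Felouzis, \emph{Interpolating hereditarily indecomposable Banach spaces}, J. Amer. Math. Soc. 13 (2000).

\bibitem{AH} S. A. Argyros and R. G. Haydon, \emph{A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem}, Acta Math. 206 (2011).

\bibitem{AR} S. A. Argyros and Th. Raikoftsalis, \emph{Banach spaces with a unique nontrivial decomposition}, Proc. Amer. Math. Soc. 136 (2008).

\bibitem{B} G. M. Bergman, \emph{Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. 200 (1974).

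\bibitem{BD} G. M. Bergman and W. Dicks, \emph{Universal derivations and universal ring constructions}, Pacific J. Math. 79 (1978).

\bibitem{Bl} B. Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed., Cambridge University Press, 1998.

\bibitem{EW} I. S. Edelstein and P. Wojtaszczyk, \emph{On projections and unconditional bases in direct sums of Banach spaces}, Studia Math. 56 (1976).

\bibitem{F} V. Ferenczi, \emph{Quotient hereditarily indecomposable Banach spaces}, Canad. J. Math. 51 (1999).

\bibitem{G} E. M. Galego, \emph{A note on extensions of Pe\l czy\'nski's decomposition method in Banach spaces}, Studia Math. 180 (2007).

\bibitem{GM1} W. T. Gowers and B. Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993).

\bibitem{GM2} W. T. Gowers and B. Maurey, \emph{Banach spaces with small spaces of operators}, Math. Ann. 307 (1997).

\bibitem{H} G. Higman, \emph{The units of group-rings}, Proc. London Math. Soc. (2) 46 (1940).

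\bibitem{L} N. J. Laustsen, \emph{$K$-theory for algebras of operators on Banach spaces}, J. London Math. Soc. (2) 59 (1999).

\bibitem{LS} R. Liu and J. Shen, \emph{Inverse-limit detection envelopes as Calkin algebras}, arXiv:2609.32330.

\bibitem{M} P. Motakis, \emph{Separable spaces of continuous functions as Calkin algebras}, J. Amer. Math. Soc. 37 (2024); arXiv:2110.10868.

\bibitem{P} A. Pe\l czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math. 19 (1960).

\bibitem{R} M. R\o rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, in Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{WZ} P. Wang and Z. Zhu, \emph{Reflexive Banach space with scalar-plus-compact property}, arXiv:2612.20780.

\bibitem{Z} D. Zisimopoulou, \emph{Bourgain-Delbaen $\mathcal L^\infty$-sums of Banach spaces}, arXiv preprint, February 2014.

\end{thebibliography}
\end{document}
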